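# Sonic resonances and small-data shock formation in the two-fluid Euler–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that laser waves in the two-fluid Euler–Maxwell system are unstable by blow-up. If the ions are heavy enough, a circularly polarized plane wave of any wavenumber and any subluminal amplitude has arbitrarily small irrotational perturbations that form a shock in finite time. For every mass ratio and on every torus, the constant equilibrium is a limit in $C^\infty$ of irrotational data that blow up, in contrast with the global regularity theorems in the whole space. The cause is a resonance at infinite frequency. A second, very weak light wave beats with the laser at the electron sound speed, and the beat traps and compresses acoustic rays.

## 1. Introduction

A weak laser wave can be steered into a shock by an arbitrarily small perturbation.

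The stability of a laser in a fluid plasma was studied by Dumas, Lu and Texier [DLT], after the semilinear theory of [LT]. For wavenumbers $|k|>\sqrt3$, they show that Raman scattering amplifies a perturbation of size $\varepsilon^K$ to size $\varepsilon^{K'}$. On the time interval they consider, the solution stays smooth and close to the laser pulse.

We ask whether a small perturbation can destroy the regularity of the solution. The available theory suggests that it cannot. Plasma oscillations have a Klein–Gordon dispersion relation, and this prevents small, localized, irrotational flows from forming shocks [Gu, GM, GIP].

We show that the protection fails near laser waves, including those below the Raman threshold. We deduce that it also fails near the equilibrium, on any torus.

### 1.1. The Euler–Maxwell equations

The system is

$$
\text{(EM)}\qquad
\left\{\begin{aligned}
&\partial_tB+\nabla\times E=0,\\
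&\partial_tE-\nabla\times B=n_ev_e-n_iv_i,\\
&\partial_tn_j+\nabla\cdot(n_jv_j)=0,\\
&\partial_tv_j+(v_j\cdot\nabla)v_j+\nabla h_j(n_j)=q_j(E+v_j\times B),
\end{aligned}\right.
$$

where $j\in\{e,i\}$ labels electrons and ions, and

$$
q_e=-1,\qquad q_i=\mu,\qquad h_j(n)=c_j^2\int_1^n m^{\gamma-2}\,dm .
$$

The speed of light is $1$, the $c_j$ are the sound speeds, $\mu$ is the mass ratio and $\gamma$ is the adiabatic exponent. Throughout,

$$
0<c_i<c_e<1,\qquad 0<\mu\le1,\qquad 1\le\gamma\le3. \tag{1.1}
$$

The system of [DLT] becomes (EM) when time and space are measured in units of $\varepsilon$ and the unknowns are rescaled. It has $\gamma=1$, $c_e=\theta_e$, $c_i=\alpha_{ie}\sqrt\varepsilon$ and $\mu=\varepsilon/\theta_e^2$. The system of [GIP] has $\gamma=2$.

We call a state *irrotational* if

$$
\nabla\cdot E=n_i-n_e,\qquad \nabla\times v_j=-q_jB\quad(j=e,i). \tag{1.2}
$$

These relations are propagated by (EM). The *equilibrium* is the state with $n_e=n_i=1$ and all other components zero.

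### 1.2. Laser waves

#### 1.2.1. The exact solutions

Write the space variable as $(x,y)\in\mathbb R\times\mathbb R^2$, and identify transverse vectors with complex numbers. For $a>0$ and $k,U\in\mathbb R$, set

$$
A=ae^{i(kx-\omega_0t)},\qquad \omega_0=(1+\mu+k^2)^{1/2}.
$$

Then

$$
n_j=1,\qquad v_j=(U,-q_jA),\qquad E=(0,-\partial_tA),\qquad B=\nabla\times(0,A) \tag{1.3}
$$

is a global irrotational solution, which we denote by $u_{a,k,U}$. It is a circularly polarized wave in a plasma that drifts with velocity $U$. The amplitudes considered in [DLT] are $a=O(\sqrt\varepsilon)$.

#### 1.2.2. Background on regularity and blow-up

In $\mathbb R^3$, small localized irrotational perturbations of the equilibrium are global. This is due to Guo [Gu] for the electron Euler–Poisson system, to Germain and Masmoudi [GM] for the electron Euler–Maxwell system, and to Guo, Ionescu and Pausader [GIP] for two fluids. Shocks are also absent for small localized solutions of the electron Euler–Poisson system on the line [GHZ].

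In periodic geometry there are lower bounds on the lifespan. We mention Zheng [Z] for the Euler–Poisson system, and Delort [De] for quasilinear Klein–Gordon equations on the circle with almost any mass.

Singularities have been constructed from data that are large, or that have a large derivative [GT, TW]. We know of no earlier example of blow-up for (EM) from irrotational data that are arbitrarily small in every $C^s$.

### 1.3. Main result: instability by shock formation

We write $v_{e,1}$ for the $x$-component of $v_e$.

**Theorem 1.** *Let $k\in\mathbb R$ and $0<a<(1-c_e^2)^{1/2}$. Assume that*

$$
4\mu c_e\le c_i(c_e^2-c_i^2)(c_e^2+k^2). \tag{1.4}
$$

*For every $s\in\mathbb N$ there is $C>0$ such that, for all small $\eta>0$, there is a smooth irrotational solution $u$ of* (EM) *with the following properties. It depends only on $(t,x)$, it satisfies*

$$
\|(u-u_{a,k,0})(0)\|_{C^s}\le C\eta,
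$$

*and its maximal existence time satisfies $T^*\le C\eta^{-1}|\ln\eta|$. Moreover,*

$$
\sup_{0\le t<T^*}\|(u-u_{a,k,0})(t)\|_{L^\infty}\le C\eta|\ln\eta|,
\qquad
\lim_{t\uparrow T^*}\ \inf_x\,\partial_xv_{e,1}(t,x)=-\infty .
$$

In the scaling of [DLT], the left-hand side of (1.4) is $O(\varepsilon)$ and the right-hand side is bounded below by a multiple of $\sqrt\varepsilon$. Thus (1.4) holds for every $k$ once $\varepsilon$ is small. The bound on $a$ says that the quiver and sound velocities together stay below the speed of light.

The next statement needs no assumption beyond (1.1).

**Theorem 2.** *On any flat three-dimensional torus, for every $s\in\mathbb N$ and $\delta>0$, there is a smooth irrotational datum within $\delta$ of the equilibrium in $C^s$ whose solution has a finite maximal existence time $T^*$. The solution stays within $\delta$ of the equilibrium in $L^\infty$ on $[0,T^*)$, and $\|\nabla v_e(t)\|_{L^\infty}\to\infty$ as $t\uparrow T^*$.*

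**Corollary 3.** *Let $\bar u$ be the equilibrium, or a wave $u_{a,k,0}$ as in Theorem 1. For every $s$ and $\delta>0$ there is an irrotational datum on $\mathbb R^3$ with no global smooth solution, which differs from $\bar u(0)$ by a $C_c^\infty$ function of $C^s$ norm at most $\delta$.*

So the theorem of [GIP] has no periodic analogue. In $\mathbb R^3$, its smallness assumption cannot be replaced by smallness in $C^s$, even for compactly supported data.

The results have the following limits.

- In Theorem 1 the wave is fixed and $\eta\to0$. The time $\eta^{-1}|\ln\eta|$ is much longer than the Raman time, and we do not claim that the narrow pulses of [DLT] blow up on the time scale studied there.
- In Theorem 2 we give no bound on $T^*$ in terms of $\delta$. The data include a small uniform drift of both fluids.

### 1.4. A quick overview of the proof

We construct an approximate travelling wave, at distance $\eta$ from the laser, in which the electron flow crosses the sound speed. At a crossing where the flow decelerates, the characteristics of one acoustic family converge at a rate $\lambda$ of order $\eta$. There the derivative of a perturbation grows like $e^{2\lambda t}$.

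The main task is to keep the perturbation itself below $e^{5\lambda t/4}$, up to a time of order $\lambda^{-1}|\ln\eta|$. At high frequencies this follows from a relative energy identity. The low frequencies may carry Raman or Brillouin instabilities, with rates far larger than $\lambda$. We decouple them to high order in $\eta$ and neutralize them by the choice of the datum. The gap between the rates $5\lambda/4$ and $2\lambda$ then yields a shock.

### 1.5. Plan

Sections 2 to 4 set up the planar equations, describe their spectrum and construct the approximate solution. Section 5 treats the low frequencies. Sections 6 and 7 contain the energy estimate and the estimates along characteristics. The datum is chosen in Section 8. Upper and lower bounds are proved in Sections 9 and 10, and Section 11 concludes. Section 12 lists the parameters.

### 1.6. A more general statement

We deduce all three results from a theorem that allows a drift. Set

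$$
\chi=\frac{\mu(1+\mu)}{c_e^2-c_i^2},\qquad V_0=U+c_e,
$$

$$
\Delta(\xi,V)=(1-V^2-a^2)\,\xi^2-\frac{4(k-V\omega_0)^2}{1-V^2}+a^2(1+\mu)\chi . \tag{1.5}
$$

**Theorem 4.** *Assume that $a>0$, $k\le0$, $10|U|\le\min(c_i,1-c_e)$ and $a^2+V_0^2<1$. Assume that there is $\kappa>0$ with*

$$
\Delta(\kappa,V_0)=0,\qquad \kappa^2\ge 3\chi\,c_e/c_i . \tag{1.6}
$$

*Then the conclusions of Theorem 1 hold with $u_{a,k,U}$ in place of $u_{a,k,0}$. The densities and longitudinal components of the solution are $2\pi/\kappa$-periodic in $x$, and so are its transverse components after multiplication by $e^{-ikx}$.*

### 1.7. Main ideas: a resonance at infinite frequency

Two light waves whose wavenumbers differ by $\kappa$ and whose frequencies differ by $\Omega$ force a density modulation with speed $\Omega/\kappa$. For weak waves and $U=0$, the relation $\Delta(\kappa,V_0)=0$ says that this speed equals $c_e$.

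The beat is not a free plasma wave, because the electron plasma frequency $\omega_e(\xi)\approx(1+c_e^2\xi^2)^{1/2}$ exceeds $c_e|\xi|$. However,

$$
\omega_e(\xi+\kappa)-\omega_e(\xi)-\Omega\longrightarrow c_e\kappa-\Omega=0\qquad(\xi\to+\infty).
$$

The beat therefore resonates with plasma waves of arbitrarily high frequency, for which the Klein–Gordon dispersion is negligible. By contrast, the resonant set of a single laser wave is bounded [DLT, Section 3].

Several ingredients come from elsewhere.

- The trapping of compression pulses in a decelerating transonic flow is classical in nozzle theory, after Kantrowitz [K] and Liu [Li].
- Growth of high Sobolev norms caused by an attractor of the characteristic flow appears in Colin de Verdière and Saint-Raymond [CS]. Maspero and Murgante [MM] generate such an attractor from a few low modes of a quasilinear dispersive equation.
- We use Lax's Riccati variables [La] and the relative energy method of Dafermos [Da].
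- Unstable modes are removed by a topological choice of the datum, as in [CMM].

What is specific here is that light creates a transonic flow at arbitrarily small amplitude, and that this flow can be followed up to the singularity without any spectral stability assumption.

## 2. The planar equations

The proof of Theorem 4 begins here. Its assumptions are in force until Section 11.1.

### 2.1. Reduction to one dimension

From now on $v_j$ and $E$ denote longitudinal components. We look for solutions depending on $(t,x)$ only, with transverse velocities $-q_jA$, transverse electric field $-\partial_tA$ and magnetic field $\nabla\times(0,A)$, where $A$ is complex-valued. Then (EM) and (1.2) reduce to

$$
\left\{\begin{aligned}
&\partial_tn_j+\partial_x(n_jv_j)=0,\\
&\partial_tv_j+\partial_x\big(\tfrac12v_j^2+h_j(n_j)\big)=F_j:=q_jE-\tfrac12q_j^2\,\partial_x|A|^2,\\
&\partial_tE=n_ev_e-n_iv_i,\qquad \partial_xE=n_i-n_e,\\
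&\partial_t^2A-\partial_x^2A+\nu A=0,\qquad \nu:=n_e+\mu n_i .
\end{aligned}\right. \tag{2.1}
$$

The functions $n_j$, $v_j$, $E$ and $e^{-ikx}A$ are $2\pi/\kappa$-periodic. All spatial integrals are over one period.

### 2.2. Riemann invariants

Let $\Gamma=(\gamma-1)/2\in[0,1]$, and define

$$
r_j^\pm=v_j\pm c_j\int_1^{n_j}m^{\Gamma-1}dm,\qquad
\Lambda_j^\pm=v_j\pm c_jn_j^\Gamma=\pm c_j+\tfrac{1+\Gamma}2r_j^\pm+\tfrac{1-\Gamma}2r_j^\mp .
$$

With $\mathrm D_j^\pm=\partial_t+\Lambda_j^\pm\partial_x$, we have

$$
\mathrm D_j^\pm r_j^\pm=F_j,\qquad \mathrm D_j^\pm\ln n_j=-\partial_xr_j^\mp. \tag{2.2}
$$

In the unknowns $r_j^\pm$, $(\partial_t\pm\partial_x)A$, $A$ and $E$, system (2.1) is a diagonal first-order hyperbolic system. Smooth data therefore generate a unique maximal smooth solution, which depends continuously on the data. It can be continued as long as these unknowns stay bounded in $C^1$ and the densities stay in a compact subset of $(0,\infty)$ [M, Chapter 2].

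### 2.3. The moving frame

Given real numbers $V$ and $\omega$, put

$$
\zeta=x-Vt,\qquad A=e^{i(kx-\omega t)}\mathcal A,\qquad \partial_tA=e^{i(kx-\omega t)}\mathcal B .
$$

Eliminate $n_e=n_i-\partial_\zeta E$. Then (2.1) becomes an autonomous system without constraints,

$$
\partial_tu=\mathcal F_{V,\omega}(u),\qquad u=(E,n_i,v_e,v_i,\mathcal A,\mathcal B).
$$

We work in the real Hilbert space

$$
\mathcal X=H^1\times (L^2)^3\times H^1\times L^2
$$

of $2\pi/\kappa$-periodic functions of $\zeta$. Its norm is denoted by $\|\cdot\|$.

## 3. The characteristic variety

The wave $u_{a,k,U}$ is a constant zero of $\mathcal F_{V_0,\omega_0}$. Let $\mathcal L_0$ be the linearization there. On the Fourier mode $e^{i\xi\zeta}$, the complexification of $\mathcal L_0$ acts by an $8\times8$ matrix $\mathcal L_0(\xi)$.

**Lemma 3.1.** *Each $\mathsf z\in\mathbb C$ is an eigenvalue of $\mathcal L_0(\xi)$ for at most finitely many real $\xi$.*

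*Proof.* Let $\xi\neq0$ and $\tau=V_0\xi+i\mathsf z$. An eigenvector gives a solution of the linearized equations proportional to $e^{i(\xi x-\tau t)}$. Let $\hat n_j,\alpha_+,\alpha_-$ be the amplitudes of the perturbations of $n_j,\mathcal A,\bar{\mathcal A}$. They determine the other components, so they do not all vanish. They satisfy

$$
d_j\hat n_j=q_j(\hat n_i-\hat n_e)+\tfrac a2q_j^2\xi^2(\alpha_++\alpha_-),\qquad
Q_\pm\alpha_\pm=a(\hat n_e+\mu\hat n_i),
$$

where

$$
d_j=(\tau-U\xi)^2-c_j^2\xi^2,\qquad Q_\pm=(\omega_0\pm\tau)^2-(k\pm\xi)^2-1-\mu .
$$

The determinant of this system is

$$
Q_+Q_-\big[(d_e-1)(d_i-\mu)-\mu\big]-\tfrac12a^2\xi^2(Q_++Q_-)\big[d_i+\mu^3d_e-\mu(1+\mu)^2\big].
$$

For fixed $\mathsf z$ it is a polynomial in $\xi$, and $d_e=2ic_e\mathsf z\xi-\mathsf z^2$. If $\mathsf z\ne0$, the coefficient of $\xi^7$ is

$$
2ic_e\mathsf z\,(c_e^2-c_i^2)(1-V_0^2)^2\neq0 .
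$$

If $\mathsf z=0$, the polynomial equals

$$
-(c_e^2-c_i^2)(1-V_0^2)\,\xi^4\,\Delta(\xi,V_0).
$$

In both cases it is not identically zero. ∎

## 4. The transonic approximate solution

Set

$$
\beta=\frac{\chi}{\kappa^2-\chi},\qquad \lambda=(1+\Gamma)c_e\kappa\,\eta .
$$

By (1.6),

$$
0<\beta\le \frac{c_i}{2c_e}. \tag{4.1}
$$

**Proposition 4.1.** *Let $M\ge3$. There are $V=V_0+O(\eta)$, $\omega=\omega_0+O(\eta^2)$ and a profile $u_*(\zeta)$ with the following properties.*

*(i) They are analytic in $\eta$. The Taylor coefficients of $u_*$ are trigonometric polynomials, and at $\eta=0$ the profile is that of $u_{a,k,U}$.*

*(ii) The continuity equations and both equations for $E$ in (2.1) hold exactly. The other equations hold up to errors that are $O(\eta^M)$ in every $C^s$.*

*(iii) We have $v_{j*}=V-c_e/n_{j*}$ and, in every $C^s$,*

$$
n_{e*}=1+\eta\cos\kappa\zeta+O(\eta^2),\qquad n_{i*}=1-\beta\eta\cos\kappa\zeta+O(\eta^2). \tag{4.2}
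$$

*Proof.* Put $v_j=V-c_e/n_j$ and $E=-\phi'$. A profile independent of $t$ solves (2.1) provided that

$$
\left\{\begin{aligned}
&\frac{c_e^2}{2n_j^2}+h_j(n_j)+q_j\phi+\frac{q_j^2}2|\mathcal A|^2=\text{const},\qquad j=e,i,\\
&\phi''=n_e-n_i,\\
&\big((\omega-iV\partial_\zeta)^2-(k-i\partial_\zeta)^2-n_e-\mu n_i\big)\mathcal A=0 .
\end{aligned}\right. \tag{4.3}
$$

The second line alone implies the continuity equations and the equations for $E$.

We solve (4.3) in formal power series in $\eta$ for $X=(n_e,n_i,\phi,\mathcal A)$, $V$ and $\omega$. We take trigonometric polynomials with real Fourier coefficients, a class that (4.3) preserves. We fix the means of $n_j,\phi,\mathcal A$ to be $1,0,a$. The constants in the first line absorb the means of those two equations.

*The linearized system.* Consider the frequencies $\pm\xi$, where $\xi=m\kappa$ and $m\ge1$. The unknowns are $\hat n_e,\hat n_i,\hat\phi$ and the two coefficients $\alpha_\pm$ of $\mathcal A$. Let $\Phi=\frac a2(\alpha_++\alpha_-)$.

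The function $c_e^2/(2n^2)+h_j(n)$ has derivative $c_j^2-c_e^2$ at $n=1$. The first two lines of (4.3) therefore linearize to an invertible system for $(\hat\phi,\hat n_i,\hat n_e)$, whose solution is

$$
\hat\phi=\Phi,\qquad \hat n_i=\chi\Phi,\qquad \hat n_e=(\chi-\xi^2)\Phi. \tag{4.4}
$$

The last line, with $\omega=\omega_0$, gives

$$
\big(-(1-V^2)\xi^2\mp2\xi(k-V\omega_0)\big)\alpha_\pm=a\big((1+\mu)\chi-\xi^2\big)\Phi. \tag{4.5}
$$

Hence the $5\times5$ matrix $\mathsf K(\xi,V)$ of the linearized system has determinant

$$
\pm(c_e^2-c_i^2)(1-V^2)\,\xi^2\,\Delta(\xi,V).
$$

For $m\ge2$, the matrix $\mathsf K(m\kappa,V_0)$ is invertible, since

$$
\Delta(m\kappa,V_0)=(1-V_0^2-a^2)(m^2-1)\kappa^2\ne0 .
$$

For $m=1$ the determinant vanishes at $V=V_0$. This zero is simple, because $k\le0<V_0$ gives

$$
\partial_V\Delta(\kappa,V_0)=-2V_0\kappa^2+\frac{8\omega_0(k-V_0\omega_0)}{1-V_0^2}-\frac{8V_0(k-V_0\omega_0)^2}{(1-V_0^2)^2}<0 .
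$$

By Jacobi's formula, the kernel of $\mathsf K(\kappa,V_0)$ is spanned by one vector $X_1$, and $\partial_V\mathsf K\,X_1$ is not in the range of $\mathsf K(\kappa,V_0)$.

For this vector $\Phi\ne0$. Otherwise $\alpha_+=-\alpha_-\ne0$, and both coefficients on the left of (4.5) would vanish, whereas their sum is $-2(1-V_0^2)\kappa^2$. By (4.4), we can normalize $X_1$ so that (4.2) holds.

*The induction.* At order $\eta$, take the profile $X_1$ and $\omega_1=0$. At order $\eta^l$ with $l\ge2$, the new unknowns are $X_l$, $\omega_l$ and $V_{l-1}$. They enter only through

- the term $\mathsf KX_l$, on the nonzero modes;
- the term $V_{l-1}\,\partial_V\mathsf K\,X_1$, on the modes $\pm\kappa$;
- the term $2\omega_0a\,\omega_l$, in the mean of the last equation.

All other terms are known trigonometric polynomials. The mean determines $\omega_l$. The modes $\pm\kappa$ determine $V_{l-1}$, and can then be solved for $X_l$. The remaining modes are solved by inverting $\mathsf K$.

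Truncate the series after order $M$, and set $\mathcal B_*=-(i\omega+V\partial_\zeta)\mathcal A_*$. The linear equation $\phi''=n_e-n_i$ remains exact. ∎

The fast electron characteristics of $u_*$ have speed

$$
\Lambda_{e*}^+-V=c_e\big(n_{e*}^\Gamma-n_{e*}^{-1}\big)=\frac\lambda\kappa\cos\kappa\zeta+O(\eta^2) \tag{4.6}
$$

in the moving frame. They are attracted to a neighbourhood of $\zeta_*:=\pi/(2\kappa)$.

### 4.1. Notation for perturbations

For any quantity $f$ attached to a solution $u$, write $\dot f=f-f_*$. The norm $\|\dot u\|$ is equivalent to the $L^2$ norm of

$$
(\dot n_j,\dot v_j,\dot E,\dot A,\partial_x\dot A,\partial_t\dot A).
$$

Let $|\dot u|_0$ be the $L^\infty$ norm of the same vector, and let

$$
|\dot u|_1=|\dot u|_0+\|(\partial_x^2\dot A,\partial_x\partial_t\dot A)\|_{L^\infty}.
$$

No derivative of the fluid variables enters these norms.

Constants denoted $C_0$ depend only on the parameters in (1.1) and on $a,k,U$. Constants denoted $C$, and those implicit in $O(\cdot)$, may depend on every parameter except $\eta$ and $t$. The number $\eta$ is always taken small enough in terms of all the others.

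## 5. Reduction of the low frequencies

Let $\mathcal L$ be the linearization of $\mathcal F_{V,\omega}$ at $u_*$. Then

$$
\mathcal L=\sum_{l<M}\eta^l\mathcal L_l+O(\eta^M),
$$

where the $\mathcal L_l$ are differential operators with trigonometric polynomial coefficients, and the remainder is small in the sense of smooth coefficients. Let $P_{m_0}$ be the projection onto the Fourier modes $m\kappa$ with $|m|\le m_0$.

**Lemma 5.1.** *For each $m_0$ there is a finite-dimensional space $\mathcal X_0\subset\mathcal X$ of trigonometric polynomials, independent of $M$ and $\eta$, with the following property. For each $M$ there are linear maps $\ell:\mathcal X\to\mathcal X_0$ and $\mathsf M:\mathcal X_0\to\mathcal X_0$, bounded uniformly in $\eta$, such that:*

*(i) $\ell$ is the identity on $\mathcal X_0$, and $\ell w$ depends only on a finite set of Fourier modes of $w$, independent of $\eta$;*

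*(ii) $\|(\ell\mathcal L-\mathsf M\ell)w\|\le C\eta^M\|w\|$;*

*(iii) $\|P_{m_0}w\|\le C(\|\ell w\|+\eta\|w\|)$.*

*Proof.* Let $\Sigma$ be the set of eigenvalues of the matrices $\mathcal L_0(m\kappa)$ with $|m|\le m_0$. On each mode $m\in\mathbb Z$, take the spectral projection of $\mathcal L_0(m\kappa)$ associated with $\Sigma$. By Lemma 3.1, only finitely many of these projections are nonzero.

Their sum $\Pi$ is real, since $\Sigma$ is invariant under conjugation. Let $\mathcal X_0$ be its range. Note that $P_{m_0}\Pi=P_{m_0}$.

We look for $\ell=\sum_{l<M}\eta^l\ell_l$ and $\mathsf M=\sum_{l<M}\eta^l\mathsf M_l$, with

$$
\ell_0=\Pi,\qquad \mathsf M_0=\mathcal L_0|_{\mathcal X_0},\qquad \ell_l\Pi=0\quad(l\ge1).
$$

At order $\eta^l$, the equation $\ell\mathcal L=\mathsf M\ell$ reads

$$
\ell_l\mathcal L_0-\mathsf M_0\ell_l-\mathsf M_l\Pi=R_l,
$$

where $R_l$ is known and depends on finitely many modes.

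On $\mathcal X_0$, this equation determines $\mathsf M_l$. On $\ker\Pi$, it is a Sylvester equation for $\ell_l$ in each Fourier mode. That equation is uniquely solvable, because the spectrum of $\mathsf M_0$ is $\Sigma$ and $\mathcal L_0$ has no eigenvalue in $\Sigma$ on $\ker\Pi$. The solution vanishes on the modes where $R_l$ does.

This gives (i). It also gives (ii), since the derivatives in $\mathcal L$ can be integrated by parts against finitely many modes. Finally, (iii) follows from $\Pi=\ell+O(\eta)$. ∎

We shall know nothing about the spectrum of $\mathsf M$. The next lemma makes this harmless.

**Lemma 5.2.** *Let $\mathsf M$ be a real $p\times p$ matrix and let $T\ge1$. There is a linear map $f\mapsto c$ on $C([0,T];\mathbb R^p)$ such that*

$$
c'=\mathsf Mc+f,\qquad \sup|c|\le C\,T^p\sup|f|,
$$

*where $C$ depends only on $p$ and on a bound for $\mathsf M$.*

*Proof.* Triangularize $\mathsf M$ by a unitary change of basis, and solve the scalar equations in succession. If the diagonal entry has nonpositive real part, solve forward from the value $0$ at $t=0$. Otherwise, solve backward from the value $0$ at $t=T$. Each step costs a factor $CT$. Take the real part of the result. ∎

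## 6. The energy estimate

Given $\sigma>0$, define the weight

$$
\mathsf s(t)=\sigma e^{5\lambda t/4}.
$$

**Proposition 6.1.** *There is $m_0$, independent of $M$, such that the following holds. Suppose that $\sigma\ge\eta^{M-2}$ and $\|\dot u(0)\|\le C\sigma$. Suppose that on $[0,t_1]$ a smooth solution satisfies*

$$
|\dot u|_0\le\eta,\qquad \|\ell\dot u\|\le\eta\,\mathsf s .
$$

*Then $\|\dot u\|\le C\mathsf s$ on $[0,t_1]$.*

*Proof.* **Step 1: the relative energy.** We work in the variables $(t,x)$. With $W_j'=h_j$, let

$$
H=\int\Big[\sum_j\frac1{|q_j|}\Big(\tfrac12n_jv_j^2+W_j(n_j)\Big)+\tfrac12\big(E^2+|\partial_tA|^2+|\partial_xA|^2+\nu|A|^2\big)\Big].
$$

The evolution equations in (2.1) are

$$
\partial_tn_j=-|q_j|\,\partial_xH_{v_j},\qquad
\partial_tv_j=-|q_j|\,\partial_xH_{n_j}+q_jH_E,\qquad
\partial_tE=-\sum_jq_jH_{v_j},
$$

together with the canonical equations for $(A,\partial_tA)$. They have the form $\partial_tu=\mathcal J\nabla H(u)$, with $\mathcal J$ skew-symmetric and independent of $u$.

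For a function or functional $G$, write

$$
G(u|u_*)=G(u)-G(u_*)-G'(u_*)\dot u .
$$

If $\partial_tu_*=\mathcal J\nabla H(u_*)+\mathsf r$, then differentiation and skew-symmetry give

$$
\frac d{dt}H(u|u_*)=\big\langle\partial_tu_*,(\nabla H)(u|u_*)\big\rangle-\big\langle\mathsf r,\nabla H(u)-\nabla H(u_*)\big\rangle .
$$

The last term is $O(\eta^M\|\dot u\|)$.

We also have $(\partial_t^2-\partial_x^2)\dot A=-\nu\dot A-\dot\nu A_*+O(\eta^M)$. It follows that

$$
\frac d{dt}\int\operatorname{Im}\big(\overline{\dot A}\,\partial_t\dot A\big)=-\int\dot\nu\,\operatorname{Im}\big(\overline{\dot A}A_*\big)+O(\eta^M\|\dot u\|).
$$

Define

$$
\mathcal E=H(u|u_*)+\omega\int\operatorname{Im}\big(\overline{\dot A}\,\partial_t\dot A\big).
$$

Adding the two identities gives

$$
\begin{aligned}
\mathcal E'={}&\sum_j\frac1{|q_j|}\int\Big[\partial_tn_{j*}\big(\tfrac12\dot v_j^2+h_j(n_j|n_{j*})\big)+\partial_tv_{j*}\,\dot n_j\dot v_j\Big]\\
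&+\int\Big[\tfrac12\partial_t\nu_*\,|\dot A|^2+\dot\nu\,\operatorname{Re}\big(\overline{(\partial_tA_*+i\omega A_*)}\,\dot A\big)\Big]+O(\eta^M\|\dot u\|).
\end{aligned} \tag{6.1}
$$

Both $\partial_t\nu_*$ and $\partial_tA_*+i\omega A_*$ are bounded by $C_0\eta$. The second integral is thus at most $C_0\eta\|\dot u\|\|\dot A\|_{L^2}$.

**Step 2: the fluid terms.** Let

$$
\mathsf e_j=\tfrac12(\dot v_j^2+c_j^2\dot n_j^2)+U\dot n_j\dot v_j,
$$

$$
\mathcal E_0=\int\Big[\sum_j\frac{\mathsf e_j}{|q_j|}+\tfrac12\big(\dot E^2+|\dot A|^2+|\partial_x\dot A|^2+|\partial_t\dot A|^2\big)\Big].
$$

Since $|U|\le c_j/10$, we have $\mathsf e_j\ge\frac9{20}(\dot v_j^2+c_j^2\dot n_j^2)$. Hence $\mathcal E_0$ is equivalent to $\|\dot u\|^2$. Expanding $H(u|u_*)$ and using $|\dot u|_0\le\eta$, we find

$$
|\mathcal E-\mathcal E_0|\le C\eta\|\dot u\|^2+C_0\|\dot u\|\,\|\dot A\|_{L^2}. \tag{6.2}
$$

Next, $\partial_tn_{j*}=-Vn_{j*}'$, $\partial_tv_{j*}=-Vc_en_{j*}'/n_{j*}^2$ and $h_j''(1)=c_j^2(2\Gamma-1)$. Up to $O(\eta^2)(\dot n_j^2+\dot v_j^2)$, the bracket in the first line of (6.1) equals

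$$
-V_0\,n_{j*}'\Big[\tfrac12\dot v_j^2+\tfrac12(2\Gamma-1)(c_j\dot n_j)^2+\varsigma_j\,\dot v_j\,(c_j\dot n_j)\Big],\qquad \varsigma_j=\frac{c_e}{c_j}\ge1 .
$$

The matrix $\begin{pmatrix}1&\varsigma_j\\ \varsigma_j&2\Gamma-1\end{pmatrix}$ has norm

$$
\Gamma+\big((1-\Gamma)^2+\varsigma_j^2\big)^{1/2}\le\sqrt2\,(1+\Gamma)\varsigma_j .
$$

By (4.1) and (4.2), $\varsigma_j|n_{j*}'|\le\kappa\eta+C\eta^2$ for both species. Also $V_0\le\frac{11}{10}c_e$ and $\frac{11}9\sqrt2<\frac74$. Therefore

$$
\mathcal E'\le\tfrac74\lambda\,\mathcal E_0+C\eta^2\|\dot u\|^2+C_0\eta\|\dot u\|\,\|\dot A\|_{L^2}+C\eta^M\|\dot u\| . \tag{6.3}
$$

**Step 3: the lower-order terms.** The norm $\|\dot u\|$ controls $\dot{\mathcal A}$ in $H^1$. By Lemma 5.1(iii),

$$
\|\dot A\|_{L^2}\le\Big(\frac{C_0}{m_0}+C\eta\Big)\|\dot u\|+C\eta\,\mathsf s .
$$

Given any $\epsilon>0$, we can therefore choose $m_0$, depending only on $\epsilon$ and $C_0$, so that

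$$
C_0\|\dot u\|\|\dot A\|_{L^2}\le\epsilon\,\mathcal E_0+\eta\,\mathsf s^2 .
$$

For $\epsilon$ small in terms of $C_0$, the bounds (6.2) and (6.3) give

$$
\mathcal E_0\le2\mathcal E+\mathsf s^2,\qquad \mathcal E'\le2\lambda\mathcal E+\lambda\,\mathsf s^2 .
$$

Since $\mathsf s^2$ grows at the rate $5\lambda/2>2\lambda$, Gronwall's lemma concludes the proof. ∎

We fix this value of $m_0$, and let $p=\dim\mathcal X_0$.

## 7. Estimates along the characteristics

In this section we assume $|\dot u|_0\le\eta$. The densities are then close to $1$, and the $\dot r_j^\pm$ can replace $(\dot n_j,\dot v_j)$ in the definition of $|\dot u|_0$.

### 7.1. The fluids

By (2.2),

$$
\mathrm D_j^\pm\dot r_j^\pm=-\Big(\tfrac{1+\Gamma}2\dot r_j^\pm+\tfrac{1-\Gamma}2\dot r_j^\mp\Big)\partial_xr_{j*}^\pm+\dot F_j+O(\eta^M), \tag{7.1}
$$

where $|\dot F_j|\le C(|\dot E|+|\dot A|+|\partial_x\dot A|)$.

Following Lax, set

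$$
b=\tfrac{1-\Gamma}2,\qquad y_j^\pm=(1+\Gamma)\,n_j^{-b}\,\partial_xr_j^\pm .
$$

Differentiating the first equation in (2.2) and using the second, we get

$$
\mathrm D_j^\pm y_j^\pm=-\tfrac12n_j^b\,(y_j^\pm)^2+(1+\Gamma)\,n_j^{-b}\,\partial_xF_j .
$$

By Gauss's law,

$$
\partial_xF_j=q_j(n_i-n_e)-\tfrac12q_j^2\partial_x^2|A|^2,
$$

so that $|\partial_x\dot F_j|\le C|\dot u|_1$. The differences $z_j^\pm:=y_j^\pm-y_{j*}^\pm$ thus satisfy

$$
\mathrm D_j^\pm z_j^\pm=-n_j^b\big(y_{j*}^\pm+\tfrac12z_j^\pm\big)z_j^\pm+g_j^\pm,\qquad |g_j^\pm|\le C\big(|\dot u|_1+\eta^M\big). \tag{7.2}
$$

Proposition 4.1 gives $\partial_xr_{j*}^\pm=(c_e\pm c_j)n_{j*}'+O(\eta^2)$. Together with (4.1), this yields

$$
y_{e*}^+=-2\lambda\sin\kappa\zeta+O(\eta^2),\qquad y_{e*}^-=O(\eta^2),\qquad |y_{i*}^\pm|\le\lambda+C\eta^2. \tag{7.3}
$$

We write

$$
Y_0=\|(z_e^-,z_i^+,z_i^-)\|_{L^\infty},\qquad Y=\max\big(Y_0,\|z_e^+\|_{L^\infty}\big),
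$$

where the norm of a vector is the largest norm of its components.

### 7.2. The light

Light crosses the fluid characteristics transversally, and this gains one derivative.

**Lemma 7.1.** *For $t_0\le t$,*

$$
|\dot u(t)|_1\le C\big(|\dot u(t_0)|_1+|\dot u(t)|_0\big)+C\int_{t_0}^t\big(|\dot u|_0(1+Y)+\eta^M\big)\,dt' .
$$

*Proof.* Let $\mathcal R$ denote any term bounded by $C(|\dot u|_0(1+Y)+\eta^M)$, and let $L_\pm=\partial_t\pm\partial_x$. Let $r$ range over the four Riemann invariants, with corresponding speeds $\Lambda^r$. We regard $\nu$ as a function of these invariants.

Differentiating the wave equation, we obtain

$$
L_\pm L_\mp\partial_x\dot A=-\sum_r\vartheta_r\,\partial_x\dot r+\mathcal R,\qquad \vartheta_r=A_*\frac{\partial\nu}{\partial r}(u_*).
$$

On the other hand, (7.1) gives $(\partial_t+\Lambda_*^r\partial_x)\dot r=\mathcal R$. Hence

$$
L_\pm\dot r=(\pm1-\Lambda_*^r)\,\partial_x\dot r+\mathcal R .
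$$

Since $|U|+c_e<1$, the factors $\pm1-\Lambda^r_*$ are bounded away from zero. Therefore

$$
L_\pm\Big[L_\mp\partial_x\dot A+\sum_r\frac{\vartheta_r}{\pm1-\Lambda_*^r}\,\dot r\Big]=\mathcal R .
$$

Integrate along the lines $x\mp t=\text{const}$. ∎

### 7.3. A criterion for blow-up

**Lemma 7.2.** *Suppose that at some time $t_1<T^*$,*

$$
|\dot u|_1\le\eta^2,\qquad Y_0\le\eta^2,\qquad \max z_e^+\le\eta^{1/2},\qquad \min z_e^+=-1 .
$$

*Then $T^*\le t_1+4$, we have $|\dot u|_0\le C\eta^2$ on $[t_1,T^*)$, and $\min\partial_xv_e\to-\infty$ as $t\uparrow T^*$.*

*Proof.* We work on $[t_1,\min(T^*,t_1+5))$.

By (7.1) and the equations for $E$ and $A$, each of $\dot r_j^\pm$, $\dot E$, $\dot A$ and $L_\pm\dot A$ has a derivative along its own characteristics bounded by $C(|\dot u|_0+\eta^M)$. Gronwall's lemma gives $|\dot u|_0\le C\eta^2$, whatever the size of $Y$.

Let $\bar Y(t)=\sup_{[t_1,t]}Y\ge1$. Lemma 7.1 gives $|\dot u|_1\le C\eta^2\bar Y$. Then (7.2) and (7.3) become

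$$
\mathrm D_j^\pm z_j^\pm=-\tfrac12n_j^b(z_j^\pm)^2+O(\eta\bar Y). \tag{7.4}
$$

Put $Z=-\min z_e^+$. Let $I$ be the largest interval starting at $t_1$ on which $Y_0$ and $\max z_e^+$ are at most $\bar Y/100$. On $I$, the function $\bar Y$ is the running maximum of $Z$.

At a time when $Z=\bar Y$, follow the characteristic through a minimum point of $z_e^+$. By (7.4), the lower right derivative of $Z$ is at least $Z^2/4$. Hence $Z$ is increasing and equals $\bar Y$ throughout $I$. It also follows that

$$
I\subset[t_1,t_1+4),\qquad \int_{t_1}^tZ^2\,dt'\le4Z(t)\quad(t\in I).
$$

Using (7.4) again on $I$, we obtain

$$
Y_0\le\eta^2+4\cdot10^{-4}Z+C\eta Z,\qquad \max z_e^+\le\eta^{1/2}+C\eta Z .
$$

Both quantities are less than $Z/200$. Thus $I=[t_1,T^*)$, and $T^*\le t_1+4$.

The continuation criterion of Section 2.2 forces $Z\to\infty$ as $t\uparrow T^*$. The last claim follows from $Y_0\le Z/100$ and

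$$
2(1+\Gamma)\,\partial_xv_e=n_e^b\,(y_e^++y_e^-). \qquad ∎
$$

## 8. Choice of the initial datum

Let $s$ be as in the statement of the theorem. Set

$$
K=6\max(p+10,\ s+2),\qquad M=K+p+10,\qquad \sigma=\eta^K,\qquad T=\frac2{3\lambda}|\ln\sigma| .
$$

There is no circularity, since $p$ does not depend on $M$. On $[0,T]$,

$$
\mathsf s(t)\le\sigma^{1/6}\le\eta^{p+10},\qquad \eta^M\le\eta^{p+10}\,\mathsf s(t). \tag{8.1}
$$

Choose a multiple $N$ of $\kappa$ in $[\eta^{-6},2\eta^{-6}]$. Let $\varphi\in\mathcal X$ have the single nonzero component

$$
v_e=-\sigma\sin N(\zeta-\zeta_*).
$$

By Lemma 5.1(i), $\ell\varphi=0$ for small $\eta$. We consider the data

$$
u(0)=u_*+\varphi+w_0,\qquad w_0\in\mathfrak B:=\{w\in\mathcal X_0:\ \|w\|\le\eta\sigma\}. \tag{8.2}
$$

They are smooth and irrotational. Since $\sigma N^s\le\eta$, they lie within $C\eta$ of $u_{a,k,U}(0)$ in $C^s$.

For the corresponding maximal solution, define

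$$
\Theta(t)=\sup_{[0,t]}\ \max\Big(\frac{\eta\|\dot u\|}{\mathsf s},\ \frac{|\dot u|_1}{\eta^2},\ \frac{Y_0}{\eta^2},\ Y\Big).
$$

This function is continuous, and $\Theta(0)<1$. The solution can be continued as long as $\Theta\le3$. Let $t_1$ be the first time in $[0,T]$ at which $\Theta=1$, with $t_1=T$ if there is none.

**Proposition 8.1.** *There is $w_0\in\mathfrak B$ for which $\|\ell\dot u\|\le\eta\,\mathsf s$ on $[0,t_1]$.*

*Proof.* Let $c=\ell\dot u$ and $f=c'-\mathsf Mc$. Note that $c(0)=w_0$.

While $\Theta\le2$, the nonlinear terms in the equation for $\dot u$ are functions of size $O(\|\dot u\|^2)$ in $L^1$, or $\zeta$-derivatives of such functions. The map $\ell$ involves only finitely many modes. By Lemma 5.1(ii), Proposition 4.1(ii) and (8.1),

$$
\|f\|\le C\big(\eta^M\|\dot u\|+\|\dot u\|^2+\eta^M\big)\le C\eta^{p+8}\,\mathsf s .
$$

Take a continuous function $\psi:\mathbb R\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\tilde f=\psi(\Theta)f$, extended by zero to $[0,T]$. By continuous dependence, the map $w_0\mapsto\tilde f$ is continuous from $\mathfrak B$ to $C([0,T];\mathcal X_0)$.

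Apply Lemma 5.2 to the matrix $\mathsf M-\frac54\lambda$ and the source $\tilde f/\mathsf s$, and multiply the result by $\mathsf s$. This gives a function $\tilde c$, depending continuously on $w_0$, with

$$
\tilde c\,'=\mathsf M\tilde c+\tilde f,\qquad \|\tilde c\|\le CT^p\eta^{p+8}\,\mathsf s\le\eta\,\mathsf s .
$$

Thus $w_0\mapsto\tilde c(0)$ maps $\mathfrak B$ continuously into itself. By Brouwer's theorem it has a fixed point.

For this fixed point, $c$ and $\tilde c$ have the same initial value. They solve the same equation on $[0,t_1]$, where $\tilde f=f$. Hence they coincide there. ∎

We fix this datum for the rest of the proof.

## 9. Upper bounds

**Proposition 9.1.** *On $[0,t_1]$,*

$$
\|\dot u\|\le C\mathsf s,\qquad |\dot u|_1\le C\eta^{-4}\mathsf s,\qquad Y_0\le C\eta^{-6}\mathsf s,\qquad \max z_e^+\le C\eta .
$$

*Proof.* The first bound follows from Propositions 6.1 and 8.1.

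For the next two, let $S_0,S_1,S_2,S_3$ be the suprema over $[0,t_1]$ of, respectively,

$$
\frac{\|(\dot r_e^-,\dot r_i^+,\dot r_i^-,\dot E,\dot A,\partial_x\dot A,\partial_t\dot A)\|_{L^\infty}}{\mathsf s},\qquad
\frac{|\dot u|_0}{\mathsf s},\qquad \frac{|\dot u|_1}{\mathsf s},\qquad \frac{Y_0}{\mathsf s}.
$$

Initially, $|\dot u|_1\le C\sigma$ and $Y\le C\eta^{-6}\sigma$. We use the following form of Gronwall's lemma: if $|\xi'|\le\frac98\lambda|\xi|+G\,\mathsf s$ for a constant $G$, then

$$
\frac{|\xi(t)|}{\mathsf s(t)}\le\frac{|\xi(0)|}\sigma+\frac{8G}\lambda .
$$

In equation (7.1) for $\dot r_e^+$, the coefficient of $\dot r_e^+$ is at most $\lambda+C\eta^2$ in absolute value. The other terms are bounded by $C(1+S_0)\mathsf s$. Hence

$$
S_1\le C\eta^{-1}(1+S_0).
$$

Since $Y\le1$, Lemma 7.1 gives

$$
S_2\le C\eta^{-1}(1+S_1).
$$

For the three families in $Y_0$, the coefficient of $z_j^\pm$ in (7.2) is at most $\lambda+C\eta^2$ in absolute value, by (7.3) and $Y_0\le\eta^2$. Hence

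$$
S_3\le C\eta^{-6}+C\eta^{-1}(1+S_2).
$$

Finally, each function in the definition of $S_0$ has $L^2$ norm at most $C\mathsf s$, and has an $x$-derivative bounded by $C(S_2+S_3)\mathsf s$. Apply the inequality

$$
\|f\|_{L^\infty}\le\rho\|\partial_xf\|_{L^\infty}+\rho^{-1/2}\|f\|_{L^2}
$$

with $\rho=\eta^4$. This gives

$$
S_0\le C\eta^4(S_2+S_3)+C\eta^{-2}.
$$

The four inequalities combine to $S_0\le C\eta^{-2}+C\eta S_0$. Consequently

$$
S_0\le C\eta^{-2},\qquad S_2\le C\eta^{-4},\qquad S_3\le C\eta^{-6}.
$$

It remains to bound $z_e^+$ from above. Where $z_e^+>0$, equation (7.2) gives

$$
\mathrm D_e^+z_e^+\le C\eta\,z_e^+-\tfrac13(z_e^+)^2+C\eta^2 .
$$

The right-hand side is negative once $z_e^+$ exceeds a large multiple of $\eta$. Initially $z_e^+\le\eta$, and the last bound follows. ∎

By (8.1) and Proposition 9.1, the first three quantities in the definition of $\Theta$ are $O(\eta)$ on $[0,t_1]$. Thus, if $t_1<T$,

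$$
\min z_e^+(t_1)=-1. \tag{9.1}
$$

## 10. Lower bound

**Proposition 10.1.** *We have $t_1<T$.*

*Proof.* Let $\zeta(t)$ be the characteristic of the family $(e,+)$ issued from $\zeta_*$, in the moving frame. By (4.6) and $|\dot u|_0\le\eta^2$,

$$
\zeta'=\frac\lambda\kappa\cos\kappa\zeta+O(\eta^2).
$$

For $C_1$ large, this vector field points inward at $\zeta_*\pm C_1\eta$. Hence $|\zeta(t)-\zeta_*|\le C_1\eta$ on $[0,t_1]$. By (7.3), we have $y_{e*}^+=-2\lambda+O(\eta^2)$ along this curve.

Let $Z(t)$ be the value of $-z_e^+$ on the curve. The choice of $\varphi$ gives $Z(0)>\frac12N\sigma$. Equation (7.2) and Proposition 9.1 give, while $Z>0$,

$$
Z'\ge(2\lambda-C\eta^2)Z-C\eta^{-4}\mathsf s .
$$

As long as $Z\ge\frac12N\mathsf s$, the last term is at most $C\eta^2Z$ in size, because $N\ge\eta^{-6}$. In that case $Z'\ge\frac32\lambda Z$. This rate exceeds that of $\mathsf s$, so the condition $Z\ge\frac12N\mathsf s$ persists. We conclude that

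$$
Z(t)\ge\tfrac12N\sigma\,e^{3\lambda t/2}\qquad\text{on }[0,t_1].
$$

At $t=T$ the right-hand side equals $N/2>1$. But $Z\le Y\le1$ on $[0,t_1]$, so $t_1<T$. ∎

## 11. Endgame

By Proposition 10.1, identity (9.1) and Proposition 9.1, the assumptions of Lemma 7.2 hold at time $t_1$. Hence

$$
T^*\le T+4\le C\eta^{-1}|\ln\eta|,
$$

and $\min\partial_xv_e\to-\infty$ as $t\uparrow T^*$. Moreover, $|\dot u|_0\le C\eta^2$ on $[0,T^*)$.

Since $\omega=\omega_0+O(\eta^2)$, the approximate solution is within $C(\eta+\eta^2t)$ of $u_{a,k,U}$ in $L^\infty$ at time $t$. This gives the $L^\infty$ bound in the statement and completes the proof of Theorem 4. ∎

### 11.1. Proof of Theorem 1

System (2.1) is invariant under the reflection $(x,v_j,E)\mapsto(-x,-v_j,-E)$, which leaves $\partial_xv_e$ unchanged. We may therefore assume $k\le0$. Take $U=0$, so that $V_0=c_e$.

Since $\mu\le1$, condition (1.4) implies $c_e^2+k^2\ge2\chi c_e/c_i$. Since $\omega_0\ge1$,

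$$
\frac{4(k-c_e\omega_0)^2}{1-c_e^2}-a^2(1+\mu)\chi\ \ge\ 4(k^2+c_e^2)-2\chi\ \ge\ 6\chi\,c_e/c_i .
$$

Also $0<1-c_e^2-a^2<1$. Thus $\Delta(\cdot,c_e)$ has a positive root that satisfies (1.6), and Theorem 4 applies. ∎

### 11.2. Proof of Theorem 2

Choose the $x$-axis along a vector of the dual lattice of the torus. For some $L>0$, all $L$-periodic functions of $x$ are then functions on the torus. It suffices to apply Theorem 4 with $k,\kappa\in(2\pi/L)\mathbb Z$ and with $u_{a,k,U}$ close to the equilibrium.

Fix a small $\epsilon>0$ with $10\epsilon\le\min(c_i,1-c_e)$. For $a=0$ and $k<0$, the positive root of $\Delta(\cdot,V)$ is

$$
\kappa(V)=\frac{2(|k|+V\omega_0)}{1-V^2}.
$$

It satisfies $\kappa(V)\ge2|k|$ and $\kappa'(V)\ge2|k|$. As $V$ ranges over $(c_e-\epsilon,c_e+\epsilon)$, the root therefore sweeps an open interval of length at least $4\epsilon|k|$.

Take $k\in(2\pi/L)\mathbb Z$ negative, with $|k|$ so large that this interval contains a point $\kappa\in(2\pi/L)\mathbb Z$ and that $4k^2\ge3\chi c_e/c_i$.

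For $a=0$, the function $\Delta(\kappa,\cdot)$ has opposite signs at $c_e\pm\epsilon$. The same is true for small $a>0$. So for each small $a$ there is $|U|<\epsilon$ with $\Delta(\kappa,c_e+U)=0$, and all the assumptions of Theorem 4 hold.

The wave $u_{a,k,U}$ is within $C_s\big(\epsilon+a(1+|k|)^{s+1}\big)$ of the equilibrium in $C^s$, at all times. Choose $\epsilon$, then $k$, then $a$, and finally $\eta$. ∎

### 11.3. Proof of Corollary 3

Let $u$ be a planar solution given by Theorem 1 or 2, with $s+1$ in place of $s$. In this subsection all fields are three-dimensional, and a tilde denotes the difference $u(0)-\bar u(0)$.

By (1.2), the field $\tilde v_i+\mu\tilde v_e$ is curl-free. It is therefore $\nabla\pi$, for a function $\pi$ with $\pi(0)=0$. Let $\psi_R=\psi(\cdot/R)$, where $\psi\in C_c^\infty(\mathbb R^3)$ equals $1$ on the unit ball. Add to $\bar u(0)$ the perturbation

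$$
\begin{aligned}
&v_e=\psi_R\tilde v_e,\qquad E=\psi_R\tilde E,\qquad n_i=\psi_R\tilde n_i,\\
&B=\nabla\times(\psi_R\tilde v_e),\qquad n_e=\psi_R\tilde n_i-\nabla\cdot(\psi_R\tilde E),\qquad v_i=\nabla(\psi_R\pi)-\mu\psi_R\tilde v_e .
\end{aligned}
$$

The resulting datum is irrotational and agrees with $u(0)$ on the ball of radius $R$. Its distance to $\bar u(0)$ in $C^s$ is at most $C\|u(0)-\bar u(0)\|_{C^{s+1}}$, uniformly in $R\ge1$.

System (EM) is symmetric hyperbolic. The characteristic speeds of $u$ are bounded on $[0,T^*)$, say by $c_*$. By uniqueness in cones [M, Chapter 2], a global smooth solution with this datum would coincide with $u$ for $|(x,y)|<R-c_*t$ and $t<T^*$.

Take $R>c_*T^*+2\pi/\kappa$. This region then contains a full period in $x$ at each time. The gradient of the solution would be unbounded on a compact set, which is a contradiction. ∎

## 12. Parameter list

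The parameters are chosen in the following order.

- $c_e,c_i,\mu,\gamma$ describe the plasma, and $a,k,U$ the laser wave.
- $\kappa$ is the wavenumber of the sonic beat, defined by (1.6).
- $m_0$ separates low from high frequencies (Proposition 6.1), and $p=\dim\mathcal X_0$.
- $K$ is the exponent of the seed, and $M$ the order of the approximate solution (Section 8).
- $\eta$ is the amplitude of the beat. It determines the compression rate $\lambda$, the seed amplitude $\sigma=\eta^K$, the seed frequency $N\approx\eta^{-6}$ and the time $T$.
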